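\documentclass[oneside,a4paper,12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GU}{GU}
\newcommand{\bG}{\mathbf G}
\newcommand{\bB}{\mathbf B}
\newcommand{\bU}{\mathbf U}
\newcommand{\bT}{\mathbf T}
\newcommand{\bL}{\mathbf L}
\newcommand{\bC}{\mathbf C}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title{Rank, Blocks and Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a prime $p$ and a bound on the rank of the defect group. We prove that the blocks of finite groups then have only finitely many Ext quivers, that their Ext algebras have presentations of bounded size, and that their Cartan invariants are at most a constant times the order of the defect group. The principal blocks have only finitely many Ext algebras. This carries Carlson's Conjecture, in the stronger form proved by Symonds, from $p$-groups to blocks.
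\end{abstract}

\maketitle

\section{Introduction}

Symonds showed in \cite{Sy1} that only finitely many graded rings occur as the mod-$p$ cohomology of a $p$-group of given rank, and he deduced Carlson's Conjecture \cite{Ca} that the same holds for given coclass. Rank here means sectional rank, the largest number of generators needed by a subgroup. The group algebra of a $p$-group is the most basic example of a block, and its cohomology ring is the Ext algebra of its one simple module. In this paper we show that the rank controls the homological algebra of every block of every finite group.

Let $k$ be an algebraic closure of $\mathbb F_p$. By the rank of a block $B$ of $kG$ we mean the rank of a defect group. The Ext algebra of $B$ is $E(B)=\bigoplus_{S,T}\Ext^*_B(S,T)$, where $S$ and $T$ run through the simple $B$-modules.

\begin{theorem}\label{th:main}
Fix $p$ and $r$, and consider all blocks $B$ of finite groups such that $B$ has rank at most $r$.
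\begin{enumerate}
\item The number of simple $B$-modules is bounded, and only finitely many series $\sum_i\dim\Ext^i_B(S,T)\,t^i$ occur for $S,T$ simple. In particular, there are only finitely many Ext quivers.
\item The algebra $E(B)$ has a presentation in which the generators and relations are bounded in number and in degree.
\item The principal blocks, and more generally the blocks whose idempotents have coefficients in a given finite field, have only finitely many Ext algebras up to graded isomorphism.
\end{enumerate}
\end{theorem}

Neither the order of the defect group nor the rank of a Sylow $p$-subgroup of $G$ is restricted. The coclass of a $p$-group bounds its rank \cite[6.1]{Sy1}, so the theorem applies to the blocks with defect groups of given coclass.

The familiar examples are the blocks with cyclic defect groups, described by Brauer trees with at most $p-1$ edges, and the 2-blocks with defect groups of coclass 1, whose quivers were listed by Erdmann \cite{Er}. These blocks fall into infinitely many Morita equivalence classes, and their Cartan invariants grow linearly with the order of the defect group. This too is a general phenomenon.

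\begin{theorem}\label{th:cartan}
There is a number $X(p,r)$ such that the Cartan invariants of any block with defect group $D$ of rank at most $r$ are at most $X(p,r)\cdot|D|$.
\end{theorem}

Brauer asked whether the Cartan invariants are always at most $|D|$, and Landrock \cite{La} showed that they are not. Theorem~\ref{th:cartan} says that Brauer's bound is correct up to a factor depending only on $p$ and the rank. The block $kD$ shows that linear growth cannot be improved.

These results should be compared with Donovan's Conjecture, that there are only finitely many Morita equivalence classes of blocks for given $|D|$. A proof has recently appeared in the preprint \cite{OA}. It bounds all the invariants above in terms of $|D|$, but says nothing about how they grow with $|D|$. We make no use of it.

Guralnick and Tiep \cite{GT} asked for a bound on $\dim H^i(G;S)$ in terms of $i$, $p$ and the rank of a Sylow $p$-subgroup, and found one for $i=1$. Malle and Robinson \cite{MR} conjecture that a block of rank $r$ has at most $p^r$ simple modules. Theorem~\ref{th:main} gives a weak form of the latter. It also gives a version of the former for all pairs of simple modules, in which only the defect group matters.

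\begin{corollary}\label{co:growth}
There is a number $X'(p,r)$ such that, if $S$ and $T$ are simple modules in a block with defect group $D$ of rank at most $r$, then $\dim\Ext^i(S,T)\leq X'(p,r)\cdot i^{a-1}$ for $i\geq1$. Here $p^a$ is the largest order of an elementary abelian subgroup of $D$.
\end{corollary}

We have not been able to remove the condition on the field of definition from Theorem~\ref{th:main}(3). To do so it would be enough to bound Morita--Frobenius numbers in terms of $p$ and $r$.

The proof depends on the classification of the finite simple groups. The theorems of \cite{Sy1} are used twice: to supply parameters of bounded degree, and in the reduction to quasisimple groups. For bounded $|D|$, a reduction of this kind for Cartan invariants is due to D\"uvel \cite{Du}.

For groups of bounded Lie rank we make quantitative the argument by which Bonnaf\'e and Rouquier \cite{BR1} showed that Deligne--Lusztig varieties generate the perfect complexes. It plays off the vanishing of ordinary cohomology against that of compactly supported cohomology, an idea that also underlies Eteve's construction of projective modules \cite{Et}.

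Classical groups of arbitrarily large Lie rank have blocks of small rank. For these we interchange runners on an abacus, following Scopes \cite{Sc}, Hiss and Kessar \cite{HK} and Dudas, Varagnolo and Vasserot \cite{DVV}. Instead of Morita equivalences we use functors that are merely injective on Ext. This property can be read off from character degrees, which lets us treat all the isolated blocks, including those of the spin groups.

\section{Generators and Relations}\label{se:gen}

The prime $p$ is fixed throughout, and bounds may depend on it. Ordinary characters are taken over a sufficiently large complete discrete valuation ring $\mathcal O$ with residue field $k$, and $\chi^\circ$ denotes the reduction of $\chi$. For a block $B$, let $c(B)$ be the sum of its Cartan invariants, let $\lambda(B)$ be the greatest composition length of $\chi^\circ$ for an irreducible character $\chi$ of $B$, and put
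\[ e_n(B)=\sum_{i\leq n}\sum_{S,T}\dim\Ext^i_B(S,T). \]
Thus $e_0(B)$ is the number of simple modules.

\begin{definition}
A set of blocks is \emph{bounded} if each of the functions $e_n$ is bounded on it. It is \emph{strongly bounded} if in addition $c(B)/|D|$ is bounded, where $D$ is a defect group of $B$.
\end{definition}

\begin{theorem}\label{th:bounded}
For each $r$, the blocks of rank at most $r$ form a strongly bounded set.
\end{theorem}

This contains Theorem~\ref{th:cartan}, and its proof begins in the next section. First we show that it implies the main theorem.

\begin{proof}[Proof of Theorem~\ref{th:main}.]
Let $B$ have defect group $D$ and fusion system $\mathcal F$. Linckelmann \cite[\S4]{Li} shows that there is a homomorphism from the ring of stable elements $H^*(D;k)^{\mathcal F}$ to the Hochschild cohomology $HH^*(B)$ that makes $E(B)$ a finitely generated module. For $D$ of bounded rank there are only finitely many such rings of stable elements and they are noetherian \cite[3.3]{Sy2}. Hence there are $\zeta_1,\ldots,\zeta_m\in HH^*(B)$, of positive even degrees $d_j$, with $m$ and the $d_j$ bounded, such that $E(B)$ is finite over the polynomial ring $R=k[\zeta_1,\ldots,\zeta_m]$. This ring acts centrally.

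We use the complexes of Benson and Carlson \cite{BC}. Represent $\zeta_j$ by a $d_j$-fold extension of $B$ by $B$, consisting of bimodules that are projective on each side. Removing the two ends leaves a complex $X_j$ with homology $B$ in degrees $0$ and $d_j-1$. Splicing infinitely many copies of $X_j$ gives a periodic resolution $X_j^\infty$ of $B$. Let $S,T$ be simple and let $I$ be an injective resolution of $T$. Then
\[ \Gamma=\Hom_B(X_1^\infty\otimes_B\cdots\otimes_BX_m^\infty\otimes_BS,\,I) \]
is a differential graded $R$-module, with $\zeta_j$ acting by the periodicity of $X_j^\infty$. Its cohomology is $\Ext^*_B(S,T)$. It is bounded below and free as a graded $R$-module, and $\Gamma\otimes_Rk=\Hom_B(X,I)$, where $X=X_1\otimes_B\cdots\otimes_BX_m\otimes_BS$.

Since $H^*(\Gamma)$ is finite over $R$, the cohomology of $\Gamma\otimes_Rk$ is finite dimensional. This holds for all $T$, so $X$ is perfect. The homology of $X$ consists of $2^m$ copies of $S$, in degrees between $0$ and $\delta=\sum(d_j-1)$. Over a self-injective algebra, a perfect complex with homology in some interval is isomorphic to a complex of projectives in that interval. Thus $H^*(\Gamma\otimes_Rk)$ lies in degrees $0$ to $\delta$, and its dimension is at most $2^me_\delta(B)$.

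The minimal model of $\Gamma$ is therefore a free $R$-module with a bounded number of generators in bounded degrees. The differentials on a given such module are the points of a scheme of finite type. Generic freeness and noetherian induction show that their cohomology modules have only finitely many tables of graded Betti numbers. This proves (1). For (2), generate $E(B)$ by the $\zeta_j$ and generators for it as an $R$-module. As relations take the centrality of the $\zeta_j$, the module relations, and expressions for $1$ and for the products of two module generators.

For (3), suppose that $B$ is defined over the finite field $\mathbb F$. Over $\mathbb F$, the degrees of the endomorphism fields of the simple modules add up to $e_0(B)$. So $B$ splits over an extension of bounded degree, and $E(B)$ is defined over that extension. By (2), $E(B)$ is determined by its multiplication table in a bounded range of degrees. This is a table of bounded size with entries in a fixed finite field.
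\end{proof}

\section{Normal Subgroups}

We use the standard Clifford theory of blocks freely.

\begin{lemma}\label{le:inner}
Let $N\unlhd G$ have index prime to $p$, and let $b$ be a $G$-stable block of $kN$ of rank at most $r$. Let $G[b]$ be the subgroup of elements that act on $b$ by inner automorphisms. Then $|G:G[b]|\leq|\GL_r(p)|^2$, and every block of $G[b]$ covering $b$ is a matrix algebra over $b$.
\end{lemma}

\begin{proof}
Let $(D,e)$ be a maximal Brauer pair for $b$. By the Frattini argument $G=N\cdot N_G(D,e)$, and the $p'$-part of $|\Aut(D)|$ divides $|\GL_r(p)|$. So $NC$ has index at most $|\GL_r(p)|$ in $G$, where $C=C_G(D)\cap N_G(D,e)$.

The source idempotents $i$ belonging to $e$ are all conjugate under the units of $b^D$. Hence each element of $C$, multiplied by such a unit, acts on the source algebra $ibi$ and fixes $Di$ pointwise. This defines a homomorphism from $C$ to the group of outer automorphisms of the interior $D$-algebra $ibi$, and its kernel lies in $G[b]$. By a theorem of Puig (\cite[14.9]{Pu}, see also \cite[\S1]{BKL}), that group embeds in the group of linear characters of the inertial quotient. Its order is therefore at most $|\GL_r(p)|$.

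The last claim is due to Dade. Write $Z=Z(b)$. The sum of the blocks of $G[b]$ covering $b$ is $b\otimes_ZA$, where $A$ is a twisted group algebra of $G[b]/N$ over $Z$. Now $Z^\times$ is the product of $k^\times$ and a group of $p$-power exponent. So $A$ is obtained by extending scalars from a twisted group algebra over $k$, which is semisimple.
\end{proof}

\begin{lemma}\label{le:clifford}
Consider a set of pairs $(b,B)$ of blocks of bounded rank, where $B$ is a block of $kG$ and one of the following holds.
\begin{enumerate}
\item $B$ covers the block $b$ of a normal subgroup $N$ of bounded index.
\item $B$ covers the block $b$ of a normal subgroup $N$ of index prime to $p$.
\item $B$ covers the block $b$ of a normal subgroup $N$ of $p$-power index.
\item $B$ dominates the block $b$ of $G/Z$, where $Z$ is central.
\end{enumerate}
If the $b$ form a bounded or strongly bounded set then so do the $B$. The converse holds in cases (1), (2) and (4).
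\end{lemma}

\begin{proof}
In the first three cases we may assume that $b$ is $G$-stable, by the Fong--Reynolds Theorem. We use the spectral sequence
\[ H^i(G/N;\Ext^j_N(S,T))\Rightarrow\Ext^{i+j}_G(S,T). \]

(1) Restriction and induction multiply composition lengths by at most $|G:N|$. So the numbers of simple modules of $b$ and $B$ have bounded ratio, as do $c(b)$ and $c(B)$, and so do the orders of the defect groups. The spectral sequence bounds $e_n(B)$ in terms of $e_n(b)$. Conversely, any simple $b$-module $V$ is a summand of the restriction of a simple $B$-module $T$. Then $\Ext^*_N(U,V)$ embeds in $\Ext^*_G(\Ind U,T)$.

(2) Combine (1) with Lemma~\ref{le:inner}.

(3) Here $G=ND$, so $G/N$ has bounded rank and $\dim H^i(G/N;k)$ is bounded for each $i$, by \cite[1.2]{Sy1}. The simple $B$-modules restrict to the multiplicity-free sums of the orbits of simple $b$-modules, one for each orbit. The spectral sequence now bounds $e_n(B)$. Inducing projective modules gives $c(B)\leq|G:N|\,c(b)$, and $|G:N|=|D:D\cap N|$.

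(4) We may assume that $Z$ is a $p$-group, so $Z\leq D$. The two blocks have the same simple modules and $c(B)=|Z|\,c(b)$. The spectral sequence for $Z\unlhd G$ has $E_2^{i,j}=\Ext^i_{G/Z}(S,T)\otimes H^j(Z;k)$, which bounds $e_n(B)$ in terms of $e_n(b)$. Conversely, $\dim E_2^{n,0}$ is at most $\dim\Ext^n_G(S,T)+\sum_{i\leq n-2}\dim E_2^{i,n-1-i}$, and we use induction on $n$.
\end{proof}

In particular, both properties pass upwards through an abelian quotient $G/N$ of any order. They are also preserved by tensor products with a bounded number of factors of positive defect.

\begin{proposition}\label{pr:reduce}
Suppose that, for every $r$, the blocks of quasisimple groups that have rank at most $r$ form a bounded set. Then the same is true for all finite groups. Likewise for strongly bounded.
\end{proposition}

\begin{proof}
By the theorems of Fong and of K\"ulshammer and Puig, in the form given in \cite[6.1]{AE}, we may replace $B$ by a Morita equivalent block with the same defect group $D$ and the following property. If $B$ covers a nilpotent block of $N\unlhd G$ then $N\leq Z(G)O_p(G)$. In particular, the Fitting subgroup is $Z(G)O_p(G)$.

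Let $E=L_1\cdots L_t$ be the product of the components of $G$. If the block of some $L_i$ lying under $B$ had central defect group, then so would that of the product of the conjugates of $L_i$, and this block would be nilpotent. So the image of $D\cap E$ in $E/Z(E)$ is a direct product of $t$ non-trivial groups, and $t\leq r$. By hypothesis and Lemma~\ref{le:clifford}(4), the blocks of the groups $E$ that arise form a (strongly) bounded set.

Let $G_0$ be the subgroup that normalises each $L_i$ and acts trivially on the Frattini quotient of $O_p(G)$. It has index at most $r!\,|\GL_r(p)|$. Put $C=C_{G_0}(E)$. The generalised Fitting subgroup contains its centraliser, so $C/Z(G)$ is a $p$-group. Also $G_0/EC$ embeds in $\prod\Out(L_i)$, which is soluble of derived length at most 3. We can therefore climb the series $E\leq EZ(G)\leq EC\leq G_0\leq G$ by a bounded number of applications of Lemma~\ref{le:clifford}.
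\end{proof}

\section{Groups of Bounded Lie Rank}

Let $\bG$ be a connected reductive group in positive characteristic different from $p$, let $F$ be a Steinberg endomorphism and put $G=\bG^F$. We assume that $F$ is a Frobenius map or that $\bG$ is simple. Then $F$ acts on the characters of a stable torus as a real number $q>1$ times a map of finite order.

\begin{theorem}\label{th:lie}
If the rank of $\bG$ is bounded then the blocks of the groups $G$ form a bounded set, and $\lambda$ is bounded on it.
\end{theorem}

We write $\kappa$ for various numbers that depend only on the rank of $\bG$. Discarding finitely many groups, we may assume that $q$ is large.

Fix an $F$-stable Borel subgroup $\bB=\bT\bU$, with $\bT$ also stable, and let $W$ be the Weyl group. A \emph{word} is a sequence $w=(s_1,\ldots,s_m)$ of simple reflections, not necessarily reduced, whose length $|w|=m$ is at most the number of positive roots. The Deligne--Lusztig variety
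\[ Y(w)=\{(g_0\bU,\ldots,g_m\bU)\mid g_{i-1}^{-1}g_i\in\bU\dot s_i\bU,\ g_m\bU=F(g_0)\bU\} \]
is smooth of dimension $m$. It is a Galois cover of the variety $X(w)$ defined in the same way using $\bB$, and the Galois group $T_w=\bT^{wF}$ is abelian of bounded rank (see \cite{DL,BR1}). For a character $\theta\colon T_w\to k^\times$, put
\[ M_w=R\Gamma_c(Y(w),k)[m],\quad M'_w=R\Gamma(Y(w),k)[m],\quad N_{w,\theta}=M'_w\otimes^L_{T_w}\theta . \]
The stabilisers in $G$ of points of $Y(w)$ are $p'$-groups, so $M_w$ is a perfect complex of $kG$-modules. Its dual is $M'_w$. Up to a shift, $N_{w,\theta}$ is the cohomology of $X(w)$ with coefficients in a local system of rank one. We write $\Hom^*$ for the sum of the morphisms of all degrees in the derived category of $kG$.

\begin{lemma}\label{le:geom}
\begin{enumerate}
\item For large $q$ the varieties $X(w)$ are affine.
\item The cone of $M_w\to M'_w$ is an iterated extension of at most $\kappa$ complexes $(M_v\otimes^L_Ak)[j]$, where $|v|<|w|$, $A\leq T_v$ and $|j|\leq\kappa$.
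\item $\dim\Hom^*(M_w,N_{u,\theta})\leq\kappa$ for all $w$, $u$ and $\theta$.
\end{enumerate}
\end{lemma}

These are variants of known facts, and we prove them in Section~\ref{se:misc}.

\begin{proof}[Proof of Theorem~\ref{th:lie}.]
By (1), we can take $M_w$ to be a minimal complex of projectives in degrees $0$ to $|w|$, and $M'_w$ to be one in degrees $-|w|$ to $0$. For a simple module $S$, let $h_w(S)=\dim\Hom^*(M_w,S)$. This is the number of copies of the projective cover of $S$ in $M_w$. Let $h^+_w(S)$ count those in positive degrees.

For $A\leq T_v$, the space $\Hom^*(M_v\otimes_A^Lk,S)$ is the hypercohomology of $A$ with coefficients in $R\Hom(M_v,S)$. Since $A$ is abelian of bounded rank, its dimension in any given degree is at most a bounded multiple of $h_v(S)$. There are no non-zero morphisms $M'_w\to S[-j]$ for $j>0$, so (2) gives
\begin{equation}\label{eq:plus}
h_w^+(S)\leq\kappa\sum_{|v|<|w|}h_v(S).
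\end{equation}

Fix $N=N_{u,\theta}$, let $[N:S]$ be the multiplicity of $S$ as a composition factor of $H^*(N)$, and put $\|w\|=\sum_Sh_w(S)[N:S]$. The term of degree 0 in $M_w$ contributes $\dim\Hom^*(M_w^0,N)$ to this sum. That is at most $\dim\Hom^*(M_w,N)$ plus the contribution of the terms in positive degrees. By (3) and \eqref{eq:plus},
\[ \|w\|\leq\kappa+2\sum_Sh^+_w(S)[N:S]\leq\kappa+2\kappa\sum_{|v|<|w|}\|v\| . \]
The number of words is bounded, so induction on $|w|$ yields
\begin{equation}\label{eq:norm}
\sum_Sh_w(S)[N_{u,\theta}:S]\leq\kappa\qquad\text{for all }w,u,\theta.
\end{equation}

Next we show that every $S$ is visible in both factors of this sum. The regular character is a linear combination of Deligne--Lusztig characters \cite[7.5]{DL}, and in fact of the characters of the $M_w$. So $h_u(S)\neq0$ for some word $u$; take one of minimal length. By (2), $\Hom^*(M'_u,S)\cong\Hom^*(M_u,S)$, and this space must lie in degree 0. An eigenvector for $T_u$ in it shows that $S$ is a quotient of $H^0(N_{u,\theta})$ for some $\theta$. It now follows from \eqref{eq:norm} that all the numbers $h_w(S)$ are bounded, and that all the $H^*(N_{u,\theta})$ have bounded length.

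Every irreducible character occurs in the cohomology of some $X(w)$ with coefficients in a local system of rank one over $\mathcal O$, so $\lambda$ is bounded. The block of $S$ determines the geometric conjugacy class of $(u,\theta)$ \cite[9.3]{BR1}. This leaves at most $|W|$ choices of $\theta$ for each $u$, so $e_0$ is bounded.

Finally, let $S$ be a quotient of $H^0(N)$ as above and let $T$ be simple. The space $\Hom^*(M'_u,T)$ has dimension $h_u(T^*)$. Taking the hypercohomology of $T_u$, we see that $\dim\Hom(N,T[n])$ is bounded for each $n$. Complete $N\to S$ to a triangle $N'\to N\to S$. The cohomology of $N'$ has bounded length and lies in degrees at most 0. Hence $\dim\Hom(N',T[n-1])$ is bounded in terms of the Ext groups between simple modules in degrees less than $n$. By induction on $n$, $\dim\Ext^n(S,T)$ is bounded.
\end{proof}

\section{Classical Groups}

We shall compare blocks of different groups by means of the following lemma.

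\begin{lemma}\label{le:transfer}
Let $H\leq G$ and let $f\in\mathcal OG$ be an idempotent that commutes with $H$. Suppose that the block $B$ contains an irreducible character $\chi$ such that $|G:H|\chi(f)/\chi(1)$ is a unit in $\mathcal O$. Then the exact functor $V\mapsto fV$ from $B$-modules to $kH$-modules is injective on $\Ext^i$ for all $i\geq0$.
\end{lemma}

\begin{proof}
The functor is a summand of restriction. Following it by the transfer gives multiplication by the central element $\Tr_H^G(f)$. This element acts on $\chi$ by the given scalar, so it is invertible in $B$.
\end{proof}

For the rest of this section $p$ is odd and $q$ is a prime power not divisible by $p$. We consider six series of groups $G_n=\bG_n^F$. Two of them are $\GL_n(q)$ and $\GU_n(q)$. The others have types $B_n$, $C_n$, $D_n$ and ${}^2D_n$, for $n\geq4$. We choose these so that $\bG_n$ has simply connected derived group and a connected centre of dimension independent of $n$, and so that omitting the $m$th node gives the Levi subgroup $\GL_m\times\bG_{n-m}$ when $n-m\geq4$. Such groups are constructed in Section~\ref{se:misc}.

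Let $G=G_n$ and let $s$ be a semisimple $p'$-element of the dual group. The union $\cE_p(G,s)$ of the Lusztig series $\cE(G,st)$, for $p$-elements $t$ commuting with $s$, is a union of blocks \cite[9.12]{CE2}. We take $s=1$ for $\GL_n$ and $\GU_n$. In the other series we take $s$ to be isolated, meaning that its connected centraliser lies in no proper Levi subgroup.

\begin{theorem}\label{th:classical}
The blocks of rank at most $r$ in these sets $\cE_p(G,s)$ form a bounded set, and $\lambda$ is bounded on it.
\end{theorem}

The centraliser $\bC$ of $s$ is connected. In types $B$, $C$ and $D$, its root system is the union of two classical systems on complementary sets of coordinates, one of which may be empty. If $F$ preserves them, we call them the \emph{factors} of $\bC$ and put $Q=q$. If $F$ interchanges them, we regard them as one factor over $\mathbb F_{q^2}$ and put $Q=q^2$. For $\GL_n$ and $\GU_n$ there is one factor, and $Q=q$ or $q^2$ respectively.

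Suppose that we split off $\GL_m(Q)$ from a factor, so as to obtain a split Levi subgroup of $\bC$. This subgroup is the centraliser of an $F$-fixed cocharacter, whose centraliser in the dual group is dual to a split Levi subgroup $L=A\times G'$ of $G$. Here $G'$ belongs to the same series as $G$, provided that it is large enough to be defined. The group $A$ is $\GL_m(Q)$, except that it is $\GL_{2m}(q)$ when $F$ interchanges two systems. We write $s=(s_1,s')$ accordingly.

By Jordan decomposition, a character in $\cE(G,s)$ has a \emph{label} for each factor, which is a $\beta$-set for $\GL_n$ and $\GU_n$ and a symbol otherwise. We think of a label as a set of beads placed on positions. Each position belongs to a \emph{row} and has a \emph{residue} in $\mathbb F_p^\times$:
\[
\begin{array}{l|l|l|l}
&\text{positions}&\text{rows}&\text{residue}\\ \hline
\GL_n&x\geq0&\text{one row}&q^x\\
\GU_n&x\geq0&x\text{ even},\ x\text{ odd}&(-q)^x\\
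\text{symbols}&(x,\pm),\ x\geq0&+,\ -&\pm Q^x
\end{array}
\]
A \emph{step} moves a bead to the next lower position in its row, and so divides its residue by $Q$. The positions of residue $j$ form \emph{runner} $j$. A \emph{hook} will mean a bead together with an empty position lower on the same runner, and the \emph{weight} is the number of hooks. Pushing all beads down their runners gives the \emph{core}; this is the usual $e$-core or $e$-cocore.

We fix a large number of beads for each factor. The \emph{content} $c=(c_j)$ of a label records the number of beads on each runner. Interchanging the rows of a symbol does not change the character, but replaces $c$ by $\bar c$, where $\bar c_j=c_{-j}$. Thus the core is equivalent to $c$ for $\beta$-sets, and to $\{c,\bar c\}$ for symbols. We call $c$ \emph{symmetric} if it is the content of a symbol and $c=\bar c$. A symbol with equal rows is \emph{degenerate} and labels two characters of the same degree.

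Jordan decomposition commutes with Lusztig induction for these groups \cite[4.7.2]{GM}. In the language just described, the facts that we need are as follows.
\begin{enumerate}
\item[(F1)] The $\chi^\circ$ with $\chi\in\cE(G,s)$ form a basic set for $\cE_p(G,s)$ (Geck and Hiss, \cite[14.4]{CE2}).
\item[(F2)] Two characters in $\cE(G,s)$ lie in the same block if and only if they have the same core in each factor and agree in any factor of weight 0. The weights are at most the rank of the block \cite{BMM,CE1}.
\item[(F3)] For $\chi\in\cE(G,s)$, the $p$-part of $|G|/\chi(1)$ is the product of a contribution from the centre, independent of $n$, and one from each hook. If the two positions of a hook differ by $h$, it contributes the $p$-part of $q^h-1$ for $\GL_n$ and of $(-q)^h-1$ for $\GU_n$. For symbols it contributes that of $Q^h-1$ or $Q^h+1$, according as the positions lie in the same row or not \cite[\S\S4.3, 4.4]{GM}.
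\item[(F4)] The part of ${}^*R^G_L\chi$ in $\cE(L,s)$ is given by restriction in the relative Weyl group \cite[\S\S3.2, 4.6]{GM}. So it involves the labels for $G'$ obtained from that of $\chi$ by $m$ steps. The labels that accompany the Steinberg character of $\GL_m(Q)$ are those obtained by moving $m$ different beads one step each, and each such move counts once.
\end{enumerate}
In (F4) a degenerate symbol stands for the sum of its two characters, and these two contribute equally to the degree of the result.

Let $B$ be a block as in the theorem and let $\cE(B)$ be its intersection with $\cE(G,s)$. There are fewer than $p$ runners and the weights are bounded, so $\cE(B)$ has bounded size.

\begin{proposition}\label{pr:functor}
There is a composite $\Theta$ of functors as in Lemma~\ref{le:transfer} with the following properties. It is injective on Ext for $B$-modules. It takes values in blocks that belong to a bounded set on which $\lambda$ is bounded. For $\chi\in\cE(B)$, the character $\Theta\chi$ is the sum of a bounded number of irreducible characters.
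\end{proposition}

If $n$ is bounded then we can use the identity functor, by Theorem~\ref{th:lie}. So we assume that $n$ is large. There are two cases.

\begin{proof}[Proof when no runner meets two rows.]
Let $e$ be the order of $Q$ modulo $p$. From each factor, of weight $w$ say, split off $\GL_{ew}(Q)$. This gives a Levi subgroup $L=A_1\times A_2\times G'$ in which the $A_i$ have bounded rank. Let $\psi=\psi_1\otimes\psi_2\otimes\psi'\in\cE(L,s)$, where the $\psi_i$ correspond to trivial characters, and $\psi'$ is labelled by the cores and agrees with $B$ in factors of weight 0. By (F3), $\psi'$ has central defect. So the block $b$ of $\psi$ belongs to a set of the required kind, by Theorem~\ref{th:lie} and Lemma~\ref{le:clifford}(4).

Let $f$ be the product of the idempotent of $b$ and the averaging idempotent of the unipotent radical, and take $H=L$. For $\chi\in\cE(B)$, every constituent of $f\chi$ has last component $\psi'$. There is only a bounded number of ways of reaching a given label by $ew$ steps, so the number of constituents is bounded.

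Now construct a particular $\chi\in\cE(B)$ by raising the top bead in one row of each core by $ew$ steps. If the core is a symbol with rows of equal length, use the row that represents the larger partition; this ensures that we cannot reach the core with its rows interchanged, unless it is degenerate. Then $f\chi=\psi$. The hooks in each factor contribute the $p$-part of $\prod_{j=1}^w(Q^{ej}-1)$, which is that of $|\GL_{ew}(Q)|$. Thus $|G|/\chi(1)$ and $|L|/\psi(1)$ have the same $p$-part, and Lemma~\ref{le:transfer} applies.
\end{proof}

In the other case there are two rows, and the residues form a single orbit under multiplication by $Q$. Consider one factor, with content $c$ and weight $w$. Call a position \emph{removable} if it has a bead and the next lower position in its row is empty. Call it \emph{addable} if it is empty and the next lower position has a bead. Let $\rho_j$ be the number of removable positions of residue $j$ minus the number of addable ones. It equals $c_j-c_{j/Q}$ minus the number of rows whose lowest position has residue $j$. So it depends only on $c$, and $\sum_j\rho_j=-2$.

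Suppose that $\rho_i(c)=m\geq w+10$ for some $i$; in particular $Q\not\equiv1$. A removable and an addable position of the same residue $j$ give a hook, on runner $j$ if the removable one is higher and on runner $j/Q$ otherwise. Hence
\begin{equation}\label{eq:hooks}
\#\{\text{removable of residue }j\}\cdot\#\{\text{addable of residue }j\}\leq w .
\end{equation}
Therefore any label $\Lambda$ of content $c$ and weight $w$ has $m$ removable positions of residue $i$ and no addable ones. Move these $m$ beads one step each. If $c$ is symmetric, do the same for residue $-i$. In that case $Q\not\equiv-1$, since otherwise $\rho_i=\rho_{-i}=-1$, so the two operations involve different runners.

Call the result $\Lambda'$, its content $c'$, and the number of beads moved $m'$. We have simply interchanged runners $i$ and $i/Q$, and perhaps also $-i$ and $-i/Q$. So $\Lambda'$ has weight $w$ and makes the same contribution to (F3) as $\Lambda$.

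\begin{lemma}\label{le:unique}
If $\Lambda''$ is obtained from $\Lambda$ by moving $m'$ different beads one step each, and it has the same core as $\Lambda'$, then $\Lambda''=\Lambda'$.
\end{lemma}

\begin{proof}
Let $\delta_j$ be the indicator function of $j$ and put $\alpha_j=\delta_j-\delta_{j/Q}$. If $\nu_j$ of the beads moved have residue $j$, then $\Lambda''$ has content $c''=c-\sum\nu_j\alpha_j$. It also has weight $w$. The only relation between the $\alpha_j$ is that their sum is 0, and $\sum\nu_j=m'$. So if $c''=c'$ then $\nu=m\delta_i$, or $m(\delta_i+\delta_{-i})$ in the symmetric case. The beads moved are then removable and $\Lambda''=\Lambda'$.

It remains to exclude the possibility that we have symbols with $c''=\bar c'\neq c'$. In this case $c$ is not symmetric.

Suppose that $Q\not\equiv-1$. From $c''+\bar c''=c'+\bar c'$ we obtain $\nu+\bar\nu=m(\delta_i+\delta_{-i})$. So $\nu=a\delta_i+b\delta_{-i}$ with $a+b=m$. We have $b\neq0$ because $c''\neq c'$, and $a\neq0$ because $c\neq\bar c$. Now
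\[ \rho_{-i}(c)-2b=\rho_{-i}(c'')=\rho_i(c')=-m, \]
so $\rho_{-i}(c)=b-a$. The label $\Lambda$ has at least $b$ removable positions of residue $-i$, hence at least $a$ addable ones. By \eqref{eq:hooks}, $w\geq ab\geq m-1$, a contradiction.

Suppose that $Q\equiv-1$, so the only residues are $\pm i$. Then $\rho_i(c'')=\rho_{-i}(c')=m-2$, and by \eqref{eq:hooks} $\Lambda''$ has no addable position of residue $i$. Divide the beads moved into maximal runs of consecutive positions in a row. The top position of each run is addable in $\Lambda''$, so it has residue $-i$. Residues alternate along a row, hence $\nu_i\leq\nu_{-i}$. But then $\rho_i(c'')=m-2\nu_i+2\nu_{-i}\geq m$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:functor} in the remaining case.]
Suppose that $\rho_i\geq w+10$ in some factor, and split off $\GL_{m'}(Q)$ to obtain $L=A\times G'$. The label $\Lambda'$ has at least $m$ addable positions, hence at least 8 removable ones. So $G'$ is defined and $s'$ is again of the kind we are considering.

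Take $H=G'$ and let $f$ be the product of four commuting idempotents: the averaging idempotent of the unipotent radical; that of a regular character of a maximal unipotent subgroup of $A$; that of $\cE_p(A,s_1)$; and that of the union of the blocks in $\cE_p(G',s')$ that have the core of $\Lambda'$ in the chosen factor. The only character in $\cE(A,s_1)$ that occurs in the Gelfand--Graev character corresponds to the Steinberg character, and it occurs once. By (F4) and Lemma~\ref{le:unique}, the effect of $f$ is to replace each label $\Lambda$ by $\Lambda'$.

If $c$ is symmetric then so is $c'$, and $\Lambda'$ is degenerate exactly when $\Lambda$ is. If neither $c$ nor $c'$ is symmetric then neither label is degenerate. In both cases $f\chi$ is irreducible. When only $c'$ is symmetric, $f\chi$ may be the sum of two irreducible characters of the same degree. Since $p$ is odd, (F3) shows that $|G:H|\chi(f)/\chi(1)$ is always a unit. So Lemma~\ref{le:transfer} applies to every block with the given cores.

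Repeat this for as long as possible and let $\Theta$ be the composite. In each factor we pass from a non-symmetric content to a symmetric one at most once. So $\Theta\chi$ has at most four constituents, however many moves there are. When we stop, $\rho_j<w+10$ for all $j$ and $\sum\rho_j=-2$. The residues form one orbit, so all the differences $c_j-c_{j'}$ are bounded. Hence the cores are bounded, and so is the Lie rank of the group we have reached. Theorem~\ref{th:lie} applies to this group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:classical}.]
By (F1), $e_0(B)=|\cE(B)|$ and every simple module $S$ occurs in $\chi^\circ$ for some $\chi\in\cE(B)$. Thus $\Theta S$ has bounded length. The embedding of $\Ext^i(S,T)$ in $\Ext^i(\Theta S,\Theta T)$ now bounds each $e_n(B)$. Since $\Theta$ is exact and faithful, $\chi^\circ$ also has bounded length for $\chi\in\cE(B)$.

Any other irreducible character $\chi$ of $B$ lies in some $\cE(G,st)$. The centraliser of $t$ is dual to an $F$-stable Levi subgroup $\mathbf M$, and $\chi^\circ=\pm(R_{\mathbf M}^{\bG}\chi_0)^\circ$ for some $\chi_0\in\cE(\mathbf M^F,s)$, as in the proof of (F1). It is enough to bound the multiplicity of each $\psi\in\cE(B)$ in $R_{\mathbf M}^{\bG}\chi_0$.

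By Jordan decomposition, this is a multiplicity in the Lusztig restriction of a unipotent character from $\bC$ to $C_{\bC}(t)$. In each factor, $C_{\bC}(t)$ is a product of a classical group and of groups $\GL_a(\pm q^h)$ with $\pm q^h\equiv1\pmod p$, where the minus sign indicates a unitary group. A unipotent character of such a linear or unitary group is a combination of Deligne--Lusztig characters, with coefficients whose absolute values add up to at most 1. Lusztig restriction to the product of one of the tori involved and the classical group is given by the formulas of Murnaghan--Nakayama and Asai \cite[\S4.6]{GM}. Up to signs and factors of 2, it is a sum over sequences of moves, each of which lowers one bead. The congruence means that the bead stays on its runner. Each move reduces the weight, so the sequences are bounded in length and in number.
\end{proof}

\section{Quasisimple Groups}

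We now show that the blocks of quasisimple groups that have rank at most $r$ form a bounded set. We may ignore finitely many groups. Schur multipliers of simple groups have rank at most 2, so Lemma~\ref{le:clifford}(4) lets us pass freely between central extensions.

A block of weight $w$ of a symmetric group has rank at least $w$, and there are only finitely many Morita equivalence classes for each $w$ \cite{Sc}. The same holds for the double covers when $p$ is odd \cite{Ke}. Lemma~\ref{le:clifford}(1) and (4) then deal with the alternating groups and their covers. For groups of Lie type in characteristic $p$, every block has defect zero or full defect, and only finitely many of these groups have Sylow $p$-subgroups of rank at most $r$.

By Theorem~\ref{th:lie}, we are left with $G=\bG^F$, where $\bG$ is simple, simply connected and classical of large rank, in characteristic different from $p$. Let the block $B$ lie in $\cE_p(G,s)$, and let $\bL$ be dual to the smallest Levi subgroup containing the connected centraliser of $s$.

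We use the theorem of Bonnaf\'e, Dat and Rouquier \cite[7.7]{BDR}, which extends \cite{BR1}, in the case where the centraliser of $s$ has cyclic component group. It says that $B$ is Morita equivalent to a block with isomorphic defect groups of a cyclic extension of $\bL^F$, and that this block covers one in $\cE_p(\bL^F,s)$. The group $\bL^F$ is an abelian extension of $[\bL,\bL]^F$, which is a direct product of simply connected groups of Lie type. By Lemma~\ref{le:clifford}, we may replace $B$ by blocks of these direct factors; at most $r$ of them have positive defect. They are labelled by isolated elements, and are unipotent if the connected centraliser of $s$ is a Levi subgroup.

Suppose first that $\bG$ has type $A$ or that $p=2$. Then the connected centraliser of $s$ is a Levi subgroup and the component group is cyclic, so we are reduced to unipotent blocks. If $p=2$, the only unipotent block of a classical group is the principal one \cite[21.14]{CE2}. The same is true for $\mathrm{SL}_n(q)$ when $p\mid q-1$ and for $\mathrm{SU}_n(q)$ when $p\mid q+1$. In these cases $r$ bounds the Lie rank and Theorem~\ref{th:lie} applies. Otherwise our group has index prime to $p$ in $\GL_n(q)$ or $\GU_n(q)$, and we use Theorem~\ref{th:classical} and Lemma~\ref{le:clifford}(2).

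Now suppose that $p$ is odd and $\bG$ has type $B$, $C$ or $D$. Then $\bG$ is the derived group of one of the $\bG_n$. If $Z$ is the Sylow $p$-subgroup of $Z(G_n)$, then $Z$ has bounded rank and $G\times Z$ has index prime to $p$ in $G_n$. By Lemma~\ref{le:clifford}(2) and (4), we may work in $G_n$, where the centraliser of $s$ is connected. The reduction above leads to unipotent blocks in type $A$, which we have dealt with, and to at most one isolated block in type $B$, $C$ or $D$. If the latter belongs to a group of large rank, we pass to the corresponding $G_{n'}$ once more and apply Theorem~\ref{th:classical}.

By Proposition~\ref{pr:reduce}, the blocks of rank at most $r$ of all finite groups form a bounded set.

It remains to see that this set is strongly bounded. Brauer's formula expresses the number of irreducible characters of $B$ as $\sum e_0(b_u)$, summed over the conjugacy classes of subsections $(u,b_u)$. There are at most $|D|$ terms, and the defect group of each $b_u$ embeds in $D$. By what we have just proved, the number of characters is at most a bounded multiple of $|D|$. But $c(B)$ is the sum of the squares of the lengths of the $\chi^\circ$. So $c(B)/|D|$ is bounded whenever $\lambda(B)$ and the rank are. The blocks of rank at most $r$ in Theorems~\ref{th:lie} and \ref{th:classical} therefore form strongly bounded sets. Every reduction in this section preserves strong boundedness, and so does Proposition~\ref{pr:reduce}. This finishes the proof of Theorem~\ref{th:bounded}, and with it the proofs of Theorems~\ref{th:main} and \ref{th:cartan}.

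\section{Miscellaneous Results}\label{se:misc}

Here we supply the proofs that were postponed.

\begin{proof}[Proof of Corollary~\ref{co:growth}.]
The module $S$ is relatively $D$-projective, so $\Ext^*_G(S,T)$ embeds in $\Ext^*_D(S,T)$. The latter is finite over $H^*(D;k)$, which has Krull dimension $a$ by Quillen's Theorem. So each series in Theorem~\ref{th:main}(1) satisfies an inequality of the required form, and there are only finitely many series and values of $a$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:geom}.]
Let $\overline X(w)\subseteq(\bG/\bB)^m$ be the variety obtained by allowing consecutive cosets to be equal. It is smooth and projective, and the complement of $X(w)$ is a divisor $D_1\cup\cdots\cup D_m$ with normal crossings. Its strata are the $X(v)$ for subwords $v$ of $w$ \cite[9.11]{DL}, \cite{BR2}.

(1) We follow \cite[9.7]{DL}. For a character $\mu$ of $\bT$, let $\mathcal L_i(\mu)$ be the class of the corresponding line bundle on the $i$th copy of $\bG/\bB$, normalised so that strictly dominant characters give ample bundles. We have $\mathcal L_m(\mu)=\mathcal L_0(F\mu)$ and $\mathcal L_i(\mu)-\mathcal L_{i-1}(s_i\mu)=\langle\mu,\alpha_i^\vee\rangle D_i$, where $\alpha_i$ is the root of $s_i$. Hence
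\[ \sum_{i=1}^m\langle\mu_i,\alpha_i^\vee\rangle D_i=\mathcal L_0(F\mu_m-s_1\mu_1)+\sum_{i=1}^{m-1}\mathcal L_i(\mu_i-s_{i+1}\mu_{i+1}). \]
Take $\mu_m,\ldots,\mu_1$ to be rapidly increasing multiples of the sum of the positive roots. For large $q$ the right hand side is ample. So $X(w)$ is the complement of an ample divisor.

(2) Let $\pi\colon Y(w)\to X(w)$ be the covering and $j\colon X(w)\to\overline X(w)$ the inclusion. Up to a shift, the cone is the cohomology of the boundary with coefficients in $Rj_*\pi_*k$. By \cite[1.2]{BR2}, the part of the normalisation of $\overline X(w)$ in $Y(w)$ that lies over $X(v)$ is a covering $\pi_v\colon Y(v)/A\to X(v)$, for some $A\leq T_v$. Since $\pi$ is tame and abelian, the restriction of $R^tj_*\pi_*k$ to $X(v)$ is made up of $\binom{|w|-|v|}{t}$ copies of $\pi_{v*}k$ \cite[\S7]{BR1}. Filter by the strata and by $t$, and observe that $R\Gamma_c(Y(v)/A,k)=R\Gamma_c(Y(v),k)\otimes^L_Ak$.

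(3) By Poincar\'e duality and the K\"unneth formula, we must bound the cohomology of $R\Gamma_c(Y(w)\times X(u),\mathcal K)\otimes^L_Gk$. Here $\mathcal K$ is an equivariant local system of rank one, whose order is prime to the defining characteristic.

Stratify by the relative position $x\in W$ of the two initial cosets. The group $\bG$ is transitive on the pairs in $\bG/\bU\times\bG/\bB$ that are in position $x$, and the stabiliser of $(\bU,x\bB)$ is connected and unipotent. So we only shift the cohomology of the stratum if we adjoin an element $g\in\bG$ that carries $(\bU,x\bB)$ to the initial pair. Then $G$ acts freely. Translating by $g^{-1}$ and putting $h=g^{-1}F(g)$, we identify the quotient with the variety $V_x$ of triples consisting of an element $h\in\bG$, a sequence of type $w$ from $\bU$ to $h\bU$, and a sequence of type $u$ from $x\bB$ to $hF(x)\bB$.

Join $h\bB$ to $hF(x)\bB$ using a fixed reduced word for $F(x)$, and forget $h$. This exhibits $V_x$ as a torsor, under a connected unipotent group, over the variety of galleries from $\bB$ to $x\bB$ of a fixed type of bounded length $l$. Partition the galleries, in the manner of Deodhar, according to the positions of their chambers relative to $x\bB$. There are at most $2^l$ pieces. On each of them the choices for successive chambers form a point, an affine line or a punctured affine line, so each piece is isomorphic to some $\mathbb A^a\times\mathbb G_m^b$. The torsor is trivial over such a piece. A tame local system of rank one on $\mathbb A^{a'}\times\mathbb G_m^b$ has compactly supported cohomology of total dimension at most $2^b$, and the bound follows.
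\end{proof}

\begin{proof}[Construction of the groups $\bG_n$.]
Let $\bG_4=(\bG_{\mathrm{sc}}\rtimes\bT_{\mathrm{ad}})\times\mathbb G_m$, where $\bG_{\mathrm{sc}}$ is simply connected of rank 4 and of the required type, and $\bT_{\mathrm{ad}}$ is a maximally split torus of the adjoint group. The centre of $\bG_4$ is connected. It has a character $\epsilon$ and a cocharacter $\epsilon^\vee$, both defined over $\mathbb F_q$, that pair to 1 with the first simple coroot and root respectively and to 0 with the others. The factor $\mathbb G_m$ lets us arrange that $\langle\epsilon,\epsilon^\vee\rangle=1$.

To pass from $\bG_n$ to $\bG_{n+1}$, adjoin dual basis vectors $\eta$ and $\eta^\vee$ to the two lattices, and a new first simple root $\eta-\epsilon$ with coroot $\eta^\vee-\epsilon^\vee$. Then continue with $\eta,\eta^\vee$ in place of $\epsilon,\epsilon^\vee$. The quotients of the lattices by the roots and by the coroots do not change. So the centre stays the same and the derived group stays simply connected. Omitting the $m$th node splits the root datum into those of $\GL_m$ and $\bG_{n-m}$.
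\end{proof}

\end{document}
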